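\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Bogoliubov--de Gennes Equation in the Classical Limit:\\ A Derivation of Superfluid Hydrodynamics}
\author{Claude}
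\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the compressible Euler equations of a superfluid, with the BCS equation of state, from the time-dependent Bogoliubov--de Gennes equation at zero temperature. The density and the interaction are of order one in microscopic units, and the result covers both sides of the BEC--BCS crossover. Convergence holds in trace norm for as long as the Euler flow is smooth. It requires only that the initial density, current and energy converge. For suitable data the error is $O(\hbar)$, and this rate is sharp for the pairing density. The proof corrects a modulated energy by a nonlinear, gauge-invariant version of the Lagrange multiplier and covariant derivative that Golse and M\"oller used for the linear Dirac equation.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the classical limit of the Bogoliubov--de Gennes (BdG) equation, which governs a gas of fermions with singlet pairing in BCS theory. The equation reads
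\begin{equation}\label{eq:BdG}
i\hbar\partial_t\Gamma=\left[\begin{pmatrix}h&2\cV\alpha\\ 2\cV\bar\alpha&-\bar h\end{pmatrix},\Gamma\right],\qquad
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},
\end{equation}
where
\[
h=\tfrac12(\hat p-A(t,x))^2+U(t,x),\qquad \hat p=-i\hbar\nabla,\qquad (\cV\alpha)(x,y)=V\!\left(\tfrac{x-y}{\hbar}\right)\alpha(x,y).
\]
The unknowns are the one-particle density operator $\gamma$ (for each spin direction) and the pairing density $\alpha$. Both act on $L^2(\R^d)$, $d\geq1$, and a bar denotes complex conjugation of the kernel. The external potentials $A,U$ are real, smooth and $\mathbb Z^d$-periodic in $x$. The parameter $\hbar$ is the ratio of the microscopic to the macroscopic length scale. The pair potential does not depend on $\hbar$, and we assume that
\begin{equation}\label{eq:V}
V(r)=-\int_{\R^d}w(k)e^{ik\cdot r}dk,\qquad w\text{ an even Schwartz function},\quad w\geq0,\quad w(0)>0.
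\end{equation}
An example is $V(r)=-\lambda e^{-|r|^2}$ with any $\lambda>0$.

As in \cite{FHSS}, all operators commute with the translations of $\mathbb Z^d$. We use the normalized trace per unit cell and its norms,
\[
\tau(B)=\hbar^d\Tr(1_{[0,1]^d}B1_{[0,1]^d}),\qquad \|B\|_1=\tau(|B|),\qquad \la B_1,B_2\ra=\tau(B_1^*B_2),\qquad \|B\|_2^2=\la B,B\ra .
\]
The operator norm is $\|B\|$, and $\rho[B](x)=\hbar^dB(x,x)$. A \emph{state} is an operator $\Gamma$ of the form \eqref{eq:BdG} with $0\leq\Gamma\leq1$. In particular $\alpha$ equals its transpose $\alpha^T$. A state has \emph{finite energy} if $\|\Lambda\gamma\Lambda\|_1<\infty$, where $\Lambda=(1+\hat p^2)^{1/2}$. Its density and current are
\[
\rho=\rho[\gamma],\qquad j=\Re\rho[(\hat p-A)\gamma].
\]
We abbreviate $\int_p=(2\pi)^{-d}\int_{\R^d}dp$ and $\int_{x,p}=\int_{\T^d}dx\int_p$. The Weyl quantization of a symbol $b$ is the operator $\hat b=\Op(b)$ with kernel $\hbar^{-d}\int_p b(\frac{x+y}2,p)e^{ip\cdot(x-y)/\hbar}$.

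The equation of state is that of the homogeneous BCS ground state. Let $\mu_*=\inf\operatorname{spec}(-\frac12\nabla^2+V)\leq0$. For each chemical potential $\mu>\mu_*$ the gap equation
\begin{equation}\label{eq:gap}
\Delta_\mu=w*\frac{\Delta_\mu}{E_\mu},\qquad E_\mu=\sqrt{\xi_\mu^2+\Delta_\mu^2},\qquad \xi_\mu(p)=\tfrac12|p|^2-\mu,
\end{equation}
has a unique positive solution (Proposition \ref{prop:gap}). It determines the momentum distribution, pair function, density and pressure
\begin{equation}\label{eq:eos}
g_\mu=\frac12\Big(1-\frac{\xi_\mu}{E_\mu}\Big),\qquad a_\mu=\frac{\Delta_\mu}{2E_\mu},\qquad n(\mu)=\int_pg_\mu,\qquad P(\mu)=\int_pE_\mu g_\mu^2 .
\end{equation}
One has $P'=n$ and $n'>0$. The equations of superfluid hydrodynamics for the local chemical potential $\mu(t,x)$ and the phase $\theta(t,x)$ are
\begin{equation}\label{eq:Euler}
\begin{cases}
\partial_tn(\mu)+\dv(n(\mu)v)=0,\qquad v=\nabla\theta-A,\\
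\partial_t\theta+\frac12|v|^2+\mu+U=0.
\end{cases}
\end{equation}
For $d=3$, the gradient of the second line gives the Euler equation with Lorentz force, and the definition of $v$ gives the London equation:
\[
\partial_tv+v\cdot\nabla v+\tfrac1n\nabla P=-\nabla U-\partial_tA+v\times(\nabla\times A),\qquad \nabla\times v=-\nabla\times A .
\]
Since $n'>0$, the system for $(\mu,v)$ is symmetric hyperbolic, so smooth data with $\mu>\mu_*$ have smooth local solutions.

Given such a solution, we write $g(t,x,p)=g_{\mu(t,x)}(p)$, and likewise $a,\xi,\Delta,E$. We compare it with a state through the modulated energy
\begin{equation}\label{eq:F}
\cF(t)=\tau\Big(\big[\tfrac12(\hat p-\nabla\theta)^2-\mu\big]\gamma\Big)+\la\alpha,\cV\alpha\ra+\int_{\T^d}P(\mu)\,dx .
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:V}, and let $(\mu,\theta)\in C^\infty([0,T]\times\T^d)$ solve \eqref{eq:Euler} with $\mu>\mu_*$. There are constants $C,\hbar_0>0$, depending only on $V,A,\mu,\theta$ and $T$, such that the following holds for $0<\hbar\leq\hbar_0$.
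\begin{enumerate}
\item Let $\Gamma(t)$ solve \eqref{eq:BdG}, starting from a finite-energy state with $\cF(0)\leq1$. Set $\kappa=(|\cF(0)|+\hbar^2)^{1/2}$. Then, for all $t\in[0,T]$, we have $|\cF(t)|\leq C\kappa^2$ and
\begin{align}
\big\|\Lambda\big(\gamma-e^{i\theta/\hbar}\,\hat g\,e^{-i\theta/\hbar}\big)\Lambda\big\|_1&\leq C\kappa,\label{eq:main1}\\
\inf_{\omega}\big\|\alpha-e^{i\theta/\hbar}\,\hat a\,\omega\,e^{i\theta/\hbar}\big\|_2&\leq C\kappa.\label{eq:main2}
\end{align}
The infimum is over multiplication operators by measurable functions $\omega$ on $\T^d$ with $|\omega|=1$. In particular,
\begin{equation}\label{eq:main3}
\|\rho-n(\mu)\|_{L^1(\T^d)}+\|j-n(\mu)v\|_{L^1(\T^d)}\leq C\kappa .
\end{equation}
\item There are initial states, which are projections, with $|\cF(0)|\leq C\hbar^2$. For them $\kappa=O(\hbar)$.
\item Suppose that $V$ is radial and that the trace-free part of $\nabla v+\nabla v^T$ is not identically zero. Then there is $c>0$ such that, for $\hbar\leq c$ and every solution with $\cF(0)\leq c$, the left side of \eqref{eq:main2} is at least $c\hbar$ at some time in $[0,T]$.
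\end{enumerate}
\end{theorem}

Parts 1 and 3 are proved in Section \ref{sec:Gronwall}, and part 2 in Section \ref{sec:data}.

\begin{remark}
The hypothesis is macroscopic. With $\mathcal E=\tau(\frac12(\hat p-A)^2\gamma)+\la\alpha,\cV\alpha\ra$ we have
\[
\cF=\mathcal E+\int_{\T^d}\Big(-v\cdot j+(\tfrac12|v|^2-\mu)\rho+P(\mu)\Big)dx .
\]
Hence $\cF(0)\to0$ whenever, at $t=0$, $\rho\to n$ and $j\to nv$ weakly and $\mathcal E\to\int(\frac12n|v|^2+\mu n-P)\,dx$. No bound on derivatives of the Wigner function is assumed, and the state need not be pure.
\end{remark}

\begin{remark}
The theorem describes the response of a superfluid at rest to a change of external potential. Take $A(0)=0$, $\theta(0)=0$ and $\mu(0)=\mu_0-U_0(x)>\mu_*$. Then $\cF(0)-\int P$ is the grand canonical BCS energy in the potential $U_0$. By \eqref{eq:mass}, Proposition \ref{prop:coercive} and part 2, its infimum is $-\int P(\mu_0-U_0)+O(\hbar^2)$. So part 1 applies with $\kappa=O(\hbar)$ to every state within $O(\hbar^2)$ of the infimum.
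\end{remark}

\begin{remark}
Pairing is essential. For $V=0$ the classical limit is a Liouville equation, under which a shear deforms the local Fermi sphere. The theorem shows that an arbitrarily weak fixed attraction restores local equilibrium, although \eqref{eq:BdG} has no collision term.

We work within the usual BCS model, which omits the direct and exchange terms \cite{HHSS,HS}. We do not derive it from the many-body Schr\"odinger equation. We also do not treat positive temperature, vacuum, or times after the first shock.
\end{remark}

The sound mode of a neutral BCS superfluid was found by Anderson \cite{And}. Formal derivations of hydrodynamic and transport equations from time-dependent BCS theory go back to Betbeder-Matibet and Nozi\`eres \cite{BN}; see \cite{TWC,US} for the nonlinear equations. The system \eqref{eq:Euler} is the standard description of cold superfluid Fermi gases \cite{GPS}. We are not aware of an earlier rigorous derivation of it from \eqref{eq:BdG}.

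The existing rigorous results concern other regimes. The closest is due to Hainzl and Schlein \cite{HSch}. They derive the time-dependent Gross--Pitaevskii equation in the limit of vanishing density, with tightly bound pairs and weak external fields. Near the critical temperature, static Ginzburg--Landau theory was derived in \cite{FHSS}, while its time-dependent version was shown to be incompatible with the BdG dynamics in \cite{FHSchS}. In mean-field scalings, where the interaction has macroscopic range, the dynamics with pairing was derived in \cite{MPS}, and a semiclassical limit of Vlasov type was obtained in \cite{CLS}. For many-body fermions, Nachtergaele and Yau \cite{NY} obtain the Euler equations under an unproved ergodicity hypothesis and cutoff assumptions. Theorem \ref{thm:main} holds at fixed density and coupling, for flows of order one, and makes no assumption on the BdG solution at positive times.

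Modulated energies go back to \cite{Yau,Bre}. They were used in \cite{LZ} for the Euler limit of the Gross--Pitaevskii equation. There the stress is a function of density and current up to a quadratic error. For \eqref{eq:BdG} it is not, and this is the main difficulty.

\section{Proof strategy}

In a frame moving with the fluid, the Wigner transform $W$ of $\Gamma$ obeys a matrix equation with leading term $\frac1{i\hbar}[\mathcal P,W]$. At local equilibrium, and up to a phase in the off-diagonal entries,
\[
\mathcal P=\begin{pmatrix}\xi&-\Delta\\-\Delta&-\xi\end{pmatrix}=EQ,\qquad Q^2=1,\qquad W=\tfrac12(1-Q).
\]
The Dirac equation has the same structure, and we take two ideas from its treatment by Golse and M\"oller \cite{GM}, which builds on \cite{GLMMS}. First, error terms that are commutators with the symbol belong to the Lagrange multiplier of the constraint $[\mathcal P,W]=0$. The equation converts them into derivatives multiplied by $\hbar$. Second, a derivative $d$ should be replaced by the covariant derivative $d+[\frac12Q\,dQ,\,\cdot\,]$, which annihilates $Q$. This is the adiabatic connection of Kato \cite{Kato}.

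In \cite{GM} the symbol is given and the problem is linear. Here $\mathcal P$ depends on the unknown, and the energy does not control its phase. In Section \ref{sec:energy} we write $\cF$ as a gauge-invariant sum of nonnegative terms. It follows that the state is within distance $\delta\simeq(\cF+C\hbar^2)^{1/2}$ of a local ground state with some unknown phase $\omega(x)$. The lower bound and the splitting of $\alpha$ follow the pattern of the static estimates in \cite{FHSS,DGHL}.

The derivative of $\cF$ contains a stress term that is linear in this distance, so Gronwall's lemma does not apply directly. Write $g=\sin^2\beta$ and $a=\sin\beta\cos\beta$, and let a dot denote the derivative along the lift of the flow of $v$ to phase space. Then
\[
\tfrac12Q\dot Q=\chi\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\chi=\dot\beta .
\]
In Section \ref{sec:Gronwall} we show that the linear stress term is the stiff part of the equation tested against this connection, rotated by $\omega$. Since $\omega$ has no useful time derivative, we replace it by a moment of $\alpha$. This gives a quadratic functional $K$ with
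\[
\frac d{dt}(\cF-\hbar K)=O(\delta^2).
\]
The replacement is legitimate because $\int_p\chi a=0$, and this identity is exactly the continuity equation.

\section{Preliminaries}

\subsection{The homogeneous ground state}

Set $b^\vee(r)=\int_pb(p)e^{ip\cdot r}$. Much of the next proposition is known \cite{HHSS,HS}. We prove it in Appendix \ref{sec:gap} in the form we need.

\begin{proposition}\label{prop:gap}
Assume \eqref{eq:V}, and let $\mu>\mu_*$.
\begin{enumerate}
\item Equation \eqref{eq:gap} has exactly one bounded solution $\Delta_\mu\geq0$ other than zero. It is even and strictly positive, and $\mu\mapsto\Delta_\mu$ is smooth with values in the Schwartz space.
\item The operator $E_\mu(-i\nabla)+V$ on $L^2(\R^d)$ is nonnegative, and its kernel is spanned by $a_\mu^\vee$.
\item $P'=n$ and $n'>0$.
\end{enumerate}
\end{proposition}

We define $\beta=\frac12\arg(\xi+i\Delta)\in(0,\frac\pi2)$. The functions $\beta$, $g$, $a$ and $E-\xi$ are real, even in $p$, smooth, and rapidly decreasing in $p$ together with all derivatives. They satisfy
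\begin{equation}\label{eq:alg}
g=\sin^2\beta,\qquad a=\sin\beta\cos\beta,\qquad \xi=E(1-2g),\qquad w*a=Ea .
\end{equation}

\subsection{Solutions of the BdG equation}

A state is called \emph{regular} if $\|\Lambda^k\gamma\Lambda^k\|_1<\infty$ for all $k$. The following is proved in Section \ref{sec:WP}.

\begin{proposition}\label{prop:WP}
Fix $\hbar>0$. Every finite-energy state generates a unique mild solution of \eqref{eq:BdG} on $[0,T]$ such that $\Gamma(t)$ is a state and $\gamma,\alpha$ are continuous in $\|\cdot\|_2$. It has finite energy, conserves $\tau(\gamma)$, and depends continuously on the datum in $\|\cdot\|_2$. If the datum is regular, then for all $k$ the maps $t\mapsto\Lambda^k\gamma\Lambda^k$ and $t\mapsto\Lambda^k\alpha\Lambda^k$ are $C^1$ in $\|\cdot\|_1$ and $\|\cdot\|_2$, respectively.
\end{proposition}

\subsection{The moving frame}

From here to the end of Section \ref{sec:Gronwall}, we replace $\gamma$ by $e^{-i\theta/\hbar}\gamma e^{i\theta/\hbar}$ and $\alpha$ by $e^{-i\theta/\hbar}\alpha e^{-i\theta/\hbar}$, keeping the same names. This transformation commutes with $\cV$. By the second line of \eqref{eq:Euler}, it changes $h$ into
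\[
\tfrac12(\hat p+v)^2+U+\partial_t\theta=\hat\xi+G,\qquad G=\tfrac12(v\cdot\hat p+\hat p\cdot v)=-\bar G .
\]
In terms of the derivation $\cD=\partial_t+\frac i\hbar[G,\,\cdot\,]$, equation \eqref{eq:BdG} becomes
\begin{align}
i\hbar\cD\gamma&=[\hat\xi,\gamma]+2(\cV\alpha)\alpha^*-2\alpha(\cV\alpha)^*,\label{eq:gamma}\\
i\hbar\cD\alpha&=N:=N_1+N_1^T,\qquad N_1:=\hat\xi\alpha+(1-2\gamma)\cV\alpha .\label{eq:alpha}
\end{align}
The modulated energy is now
\[
\cF=\tau(\hat\xi\gamma)+\la\alpha,\cV\alpha\ra+\int_{x,p}Eg^2 .
\]
The upper left block of $\Gamma-\Gamma^2$ is
\begin{equation}\label{eq:R}
R:=\gamma-\gamma^2-\alpha\alpha^*,\qquad 0\leq R\leq1 .
\end{equation}
Hence $\|\alpha\|_2^2\leq\tau(\gamma)$. Since $0\leq\gamma\leq1$, it follows that, with $C_1=1+\|\mu\|_\infty+\|V\|_\infty$,
\begin{equation}\label{eq:mass}
\cF\geq\tau(\gamma)+\tau\big((\tfrac12\hat p^2-C_1)\gamma\big)\geq\tau(\gamma)-\int_p(C_1-\tfrac12|p|^2)_+ .
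\end{equation}
Thus $\cF(0)\leq1$ implies $\tau(\gamma(t))\leq M$ for all $t$, with $M$ independent of $\hbar$. We assume this bound in Sections \ref{sec:energy} and \ref{sec:Gronwall}.

\section{Notations and definitions}\label{sec:notation}

\subsection{Kernels}

We identify an operator $B$ with its rescaled kernel
\[
B^\sharp(X,r)=\hbar^dB(x,y),\qquad x=X+\tfrac{\hbar r}2,\quad y=X-\tfrac{\hbar r}2 .
\]
Then $\la\cdot,\cdot\ra$ is the scalar product of $L^2(\T^d_X\times\R^d_r)$, and $\hat b^\sharp=b^\vee$. We also regard unbounded elements of this $L^2$ space as operators. The usual H\"older inequalities hold for $\tau$, and transposition preserves $\la\cdot,\cdot\ra$. The map $\cV$ multiplies $B^\sharp$ by $V(r)$. Since $\cV B=-\int w(k)e^{ik\cdot x/\hbar}Be^{-ik\cdot x/\hbar}dk$, we have
\begin{equation}\label{eq:Vbounds}
\|\cV B\|\leq\|w\|_{L^1}\|B\|,\qquad\|\Lambda^k\cV B\|_2\leq C_k\|\Lambda^kB\|_2,\qquad\cV\hat b=-\Op(w*b).
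\end{equation}
On rescaled kernels, $\cD$ acts as
\begin{equation}\label{eq:Dkernel}
\partial_t+v^+\cdot\nabla_X+v^-\cdot\nabla_r+(\dv v)^+,\qquad f^+:=\frac{f(x)+f(y)}2,\quad f^-:=\frac{f(x)-f(y)}\hbar .
\end{equation}
Therefore $\dot\cV:=[\cD,\cV]$ is multiplication by the uniformly bounded real function $v^-\cdot\nabla V(r)$.

\subsection{Weyl calculus}

Let $\sS$ be the space of smooth symbols on $[0,T]\times\T^d\times\R^d$ all of whose derivatives decrease rapidly in $p$. We write $O_\sS(\hbar^k)$ for $\hbar^k\Op(b_\hbar)$, where $b_\hbar$ is bounded in $\sS$. Such an operator is $O(\hbar^k)$ in $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$, even after multiplication on both sides by powers of $\Lambda$. (For $\|\cdot\|_1$, factor out $\Lambda^{-d}$, whose norm $\|\cdot\|_2$ is finite and independent of $\hbar$.)

Let $\{b,c\}=\nabla_pb\cdot\nabla_xc-\nabla_xb\cdot\nabla_pc$. If $b\in\sS$, and $c$ is the sum of an element of $\sS$ and a polynomial in $p$ with smooth coefficients, then \cite[Chapter 4]{Zw}
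\begin{equation}\label{eq:Moyal}
\hat b\hat c=\Op\big(bc+\tfrac\hbar{2i}\{b,c\}\big)+O_\sS(\hbar^2),\qquad\tfrac i\hbar[\hat c,\hat b]=\Op(\{c,b\})+O_\sS(\hbar^2),
\end{equation}
and the first formula also holds with $b$ and $c$ exchanged. Moreover $\rho[\hat b]=\int_pb$ and $\tau(\hat b\hat c)=\int_{x,p}bc$. The bracket of two symbols that are even in $p$ is odd in $p$. We say ``by parity'' when we use that odd symbols have zero integral in $p$. Real even symbols have real symmetric kernels.

For $b\in\sS$, the columns $\hbar^{d/2}\hat b(\cdot,y)$ are bounded in $L^2(\R^d)$ uniformly in $y$ and $\hbar$, and so are those of $\Lambda\hat b$. Hence, for real $b$ and for functions $f$ on $\T^d$,
\begin{equation}\label{eq:columns}
\|\Lambda\hat bf\|_2\leq C\|f\|_{L^2},\qquad\|\rho[\hat bB]\|_{L^2}\leq C\|B\|_2,\qquad\|\rho[\hat bB\hat b]\|_{L^\infty}\leq C\|B\| .
\end{equation}

The derivative of a symbol along the flow is
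\[
\dot b:=\partial_tb+\{v\cdot p,b\}.
\]
It preserves parity in $p$, and $\frac d{dt}\int_{x,p}b=\int_{x,p}\dot b$ for $b\in\sS$. A direct computation gives $\cD\hat\xi=\Op(\dot\xi)$. By \eqref{eq:Moyal},
\begin{equation}\label{eq:Dsymbol}
\cD\hat b=\Op(\dot b)+O_\sS(\hbar^2)\qquad\text{for }b\in\sS\text{ and for }b=E .
\end{equation}
Finally, $E\geq c(1+|p|^2)$. So G\aa rding's inequality \cite[Chapter 4]{Zw} gives, for small $\hbar$,
\begin{equation}\label{eq:Garding}
c\Lambda^2\leq\hat E\leq C\Lambda^2,\qquad\pm\Op(\dot E)\leq C\Lambda^2 .
\end{equation}

\subsection{Miscellaneous}

The letters $c,C$ denote positive constants independent of $\hbar$, $t$ and the state, and $\hbar$ is always small. Unless another norm is shown, an error $O(\cdot)$ is measured in $\|\cdot\|_2$ for operators and in $L^2(\T^d)$ for functions. We set $\la r\ra=(1+|r|^2)^{1/2}$.

\section{Modulated energy for the BdG equation}\label{sec:energy}

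In this section the time is fixed, $\Gamma$ is any finite-energy state with $\tau(\gamma)\leq M$, and we use only that $\mu$ is smooth with values above $\mu_*$. Set
\[
q:=\gamma-\hat g,\qquad LB:=\hat EB+\cV B .
\]
The map $L$ is symmetric and commutes with multiplication on the right by functions. By \eqref{eq:alg}, \eqref{eq:Vbounds} and \eqref{eq:Moyal},
\begin{equation}\label{eq:La}
L\hat a=\hbar\hat c_1+O_\sS(\hbar^2),\qquad c_1=\tfrac1{2i}\{E,a\}\ \text{ odd in }p .
\end{equation}

\subsection{Completing the square}

\begin{lemma}\label{lem:square}
For $e=E$ and for $e=\dot E$,
\[
\tau\big(\Op(e(1-2g))\gamma\big)+\int_{x,p}eg^2=\la q,\hat eq\ra+\la\alpha,\hat e\alpha\ra+\tau(\hat eR)+O(\hbar^2).
\]
In particular,
\begin{equation}\label{eq:square}
\cF=\la q,\hat Eq\ra+\la\alpha,L\alpha\ra+\tau(\hat ER)+O(\hbar^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:Moyal} we have $\Op(e(1-2g))=\hat e-\hat e\hat g-\hat g\hat e+O_\sS(\hbar^2)$ and $\int_{x,p}eg^2=\la\hat g,\hat e\hat g\ra+O(\hbar^2)$. By \eqref{eq:R},
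\[
\tau(\hat e\gamma)=\la\gamma,\hat e\gamma\ra+\la\alpha,\hat e\alpha\ra+\tau(\hat eR).
\]
The first claim follows, because $\la\gamma,\hat e\gamma\ra-2\Re\la\hat e\hat g,\gamma\ra+\la\hat g,\hat e\hat g\ra=\la q,\hat eq\ra$. For \eqref{eq:square}, use $\xi=E(1-2g)$.
\end{proof}

\subsection{Distance to local equilibrium}

\begin{lemma}\label{lem:fibre}
If $\|\Lambda B\|_2<\infty$ and $\rho[\hat aB]=0$, then $\la B,LB\ra\geq c\|\Lambda B\|_2^2$.
\end{lemma}

\begin{proof}
The map $L$ acts on each column $B(\cdot,y)$ separately, and the hypothesis says that this column is orthogonal to $\hat a(\cdot,y)$. Put $x=y+\hbar r$. Then $\hat E$ becomes the Weyl quantization $E_{\hbar,t,y}$, with parameter one, of the symbol $E(t,y+\hbar r,p)$. By \eqref{eq:Garding}, it suffices to show
\[
\la f,(E_{\hbar,t,y}+V)f\ra\geq c\la f,E_{\hbar,t,y}f\ra\qquad\text{for }f\in H^1(\R^d_r),\quad f\perp a^\vee(t,y+\tfrac{\hbar r}2,r),
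\]
uniformly in $t,y$ and small $\hbar$.

Suppose this fails. Then there are $\hbar_k\to0$, $(t_k,y_k)\to(t,y)$ and $f_k$ satisfying the orthogonality condition, such that the corresponding operators $E_k$ satisfy
\[
\la f_k,E_kf_k\ra=1,\qquad\limsup\,\la f_k,Vf_k\ra\leq-1 .
\]
By \eqref{eq:Garding}, a subsequence of $f_k$ converges weakly in $H^1$ to some $f$. Write $\mu=\mu(t,y)$. Then $f\perp a_\mu^\vee$. By Rellich's theorem and the decay of $V$, we also have $\la f,Vf\ra\leq-1$, so $f\neq0$.

For a Schwartz function $\phi$, $E_k\phi$ converges in $L^2$ to $E_\mu(-i\nabla)\phi$. Since $E_k\geq0$, we have $1\geq2\Re\la f_k,E_k\phi\ra-\la\phi,E_k\phi\ra$. Let $k\to\infty$, and then let $\phi\to f$ in $H^1$. This gives $\la f,E_\mu(-i\nabla)f\ra\leq1$. Therefore $\la f,(E_\mu(-i\nabla)+V)f\ra\leq0$, which contradicts part 2 of Proposition \ref{prop:gap}.
\end{proof}

\begin{proposition}\label{prop:coercive}
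There is a constant $C_0$ such that $\delta^2:=\cF+C_0\hbar^2\geq\hbar^2$. There is also a measurable function $\omega$ on $\T^d$, with $|\omega|=1$, such that $\eta:=\alpha-\hat a\omega$ satisfies
\begin{equation}\label{eq:coercive}
\|\Lambda q\|_2^2+\|\Lambda\eta\|_2^2+\|\Lambda R\Lambda\|_1\leq C\delta^2 .
\end{equation}
\end{proposition}

\begin{proof}
\underline{The splitting of $\alpha$.} We have $\rho[\hat a^2]=\int_pa^2+O(\hbar)\geq c$ pointwise. Define
\[
f=\rho[\hat a\alpha]/\rho[\hat a^2],\qquad\eta_0=\alpha-\hat af .
\]
Then $\rho[\hat a\eta_0]=0$, and $\|f\|_{L^2}\leq C$ by \eqref{eq:columns}. By \eqref{eq:La} and parity, $\rho[\hat aL\hat a]$ is $O(\hbar^2)$ in $L^\infty$. Hence
\[
\la\alpha,L\alpha\ra=\int|f|^2\rho[\hat aL\hat a]\,dx+2\Re\la(L\hat a)f,\eta_0\ra+\la\eta_0,L\eta_0\ra\geq c\|\Lambda\eta_0\|_2^2-C\hbar\|\eta_0\|_2-C\hbar^2,
\]
by Lemma \ref{lem:fibre}. Together with \eqref{eq:square} and \eqref{eq:Garding}, this gives the first claim. It also gives \eqref{eq:coercive} with $\eta_0$ in place of $\eta$.

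\underline{The modulus of $f$.} We show that $|f|=1+O(\delta)$. Let
\[
\varphi=\rho[\hat a\alpha\hat a],\qquad m=\rho[\hat a^3].
\]
Then $|\varphi|\leq C$ pointwise by \eqref{eq:columns}, and $c\leq m\leq C$. Since $\alpha^T=\alpha$, we have $f\hat a=\alpha-\eta_0^T$. Therefore
\[
\alpha\hat a=\hat af\hat a+O(\delta)=\hat a\alpha+O(\delta)=\hat a^2f+O(\delta).
\]
Applying $\rho[\hat a\,\cdot\,]$ gives $\varphi=mf+O(\delta)$.

Next, $\|R\|_2^2\leq\tau(R)\leq C\delta^2$ and $\gamma^2-\hat g^2=q\gamma+\hat gq=O(\delta)$. Since $g-g^2=a^2$, identity \eqref{eq:R} yields $\alpha\alpha^*=\hat a^2+O(\delta)$. Complex conjugation gives $\alpha^*\alpha=\hat a^2+O(\delta)$, and hence $\alpha^*\hat af=\hat a^2+O(\delta)$. Applying $\rho[\hat a\,\cdot\,]$ gives $\bar\varphi f=m+O(\delta)$.

Since $\varphi$ is bounded, the two relations imply $|\varphi|^2=m^2+O(\delta)$. Thus $|\varphi|=m+O(\delta)$ and $|f|=1+O(\delta)$.

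Set $\omega=f/|f|$, with $\omega=1$ where $f=0$. Then $\eta=\eta_0+\hat a(f-\omega)$, and \eqref{eq:columns} completes the proof.
\end{proof}

We will often use that $\la B_1\omega,B_2\omega\ra=\la B_1,B_2\ra$. The phase $\omega$ need not be close to a constant, but it varies little on the microscopic scale.

\begin{lemma}\label{lem:phase}
For all $r\in\R^d$,
\begin{equation}\label{eq:translate}
\|\omega(\cdot+\hbar r)-\omega\|_{L^2(\T^d)}\leq C\delta\la r\ra .
\end{equation}
Moreover, in $L^2(\T^d\times\R^d)$,
\begin{equation}\label{eq:alphasharp}
\|\alpha^\sharp-a^\vee(X,r)\,\omega(X)\|+\|\hbar\nabla_X\alpha^\sharp\|\leq C\delta .
\end{equation}
\end{lemma}

\begin{proof}
The symmetry of $\alpha$ gives $[\hat a,\omega]=\eta^T-\eta=O(\delta)$. Since $a>0$, there is $r_0>0$ with $a^\vee(X,r)\geq c$ for $|r|\leq r_0$. Hence
\[
\int_{|r|\leq r_0}\|\omega(\cdot+\hbar r)-\omega\|_{L^2}^2\,dr\leq C\delta^2 .
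\]
For every $k\in\R^d$ we have
\[
|e^{ik\cdot r}-1|^2\leq4\la r\ra^2\min(1,|k|^2)\leq C\la r\ra^2\int_{|r'|\leq r_0}|e^{ik\cdot r'}-1|^2dr' .
\]
So Parseval's identity proves \eqref{eq:translate}. The first bound in \eqref{eq:alphasharp} follows, because $\alpha^\sharp=a^\vee(X,r)\,\omega(X-\frac{\hbar r}2)+\eta^\sharp$. Similarly, $[\hat b,\omega]=O(\delta)$ for each $b\in\sS$.

Finally, $\hat p\alpha=\Op(pa)\omega+O(\delta)$ by \eqref{eq:coercive}. Transposition gives $\alpha\hat p=\omega\Op(pa)+O(\delta)$. Hence $[\hat p,\alpha]=O(\delta)$, and $[\hat p,\alpha]^\sharp=-i\hbar\nabla_X\alpha^\sharp$.
\end{proof}

\subsection{Initial data}\label{sec:data}

\begin{proof}[Proof of part 2 of Theorem \ref{thm:main}]
The operator $\hat\beta$ is real and symmetric. In the moving frame, put
\[
\gamma=\sin^2\hat\beta,\qquad\alpha=\sin\hat\beta\cos\hat\beta .
\]
Then $\Gamma$ is a projection, so $R=0$. Also $\|\Lambda\gamma\Lambda\|_1\leq\|\Lambda\hat\beta\|_2^2\leq C$.

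By \eqref{eq:Moyal}, the operator $z(s)=e^{is\hat\beta}-1-\Op(e^{is\beta}-1)$ satisfies $z(0)=0$ and $z'=i\hat\beta z+O_\sS(\hbar)$. Therefore $\|z(s)\|_2\leq C\hbar$ for $|s|\leq2$. Since $\Lambda\hat\beta$ is bounded, the same equation gives $\|\Lambda z(s)\|_2\leq C\hbar$. Taking $s=\pm2$, we obtain
\[
\|\Lambda q\|_2+\|\Lambda(\alpha-\hat a)\|_2\leq C\hbar .
\]
By \eqref{eq:square} and \eqref{eq:La}, $\cF=\la\hat a,L\hat a\ra+O(\hbar^2)$. This is $O(\hbar^2)$ by parity.
\end{proof}

\section{Gronwall estimate for the modulated energy}\label{sec:Gronwall}

In Sections \ref{sec:stress}--\ref{sec:corrector} the solution is regular. At each time, $\delta,\omega,\eta$ are given by Proposition \ref{prop:coercive}; we never differentiate $\omega$ or $\eta$ in time. Set $\chi=\dot\beta\in\sS$. It is real and even in $p$, and \eqref{eq:alg} gives
\begin{equation}\label{eq:chi}
\dot g=2a\chi,\qquad\dot a=(1-2g)\chi .
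\end{equation}
Integrating by parts in $p$ and using the first line of \eqref{eq:Euler}, we find
\begin{equation}\label{eq:orth}
2\int_pa\chi=\int_p\dot g=\partial_tn+v\cdot\nabla n+n\dv v=0 .
\end{equation}
Since $L\alpha=L\eta+(L\hat a)\omega$, we also have
\begin{equation}\label{eq:Lalpha}
\|\Lambda^{-1}L\alpha\|_2\leq C\delta .
\end{equation}

\subsection{The stress term}\label{sec:stress}

\begin{lemma}\label{lem:stress}
We have $\frac d{dt}\cF=-\cS+O(\delta^2)$, where
\[
\cS:=2\la\Op(E\dot g),q\ra+2\Re\la\Op(\dot a)\omega,L\alpha\ra .
\]
\end{lemma}

\begin{proof}
For a real symbol $b$, equation \eqref{eq:gamma} gives
\begin{equation}\label{eq:test}
\frac d{dt}\tau(\hat b\gamma)=\tau((\cD\hat b)\gamma)+\tfrac i\hbar\tau([\hat\xi,\hat b]\gamma)-\tfrac4\hbar\Im\la\cV\alpha,\hat b\alpha\ra .
\end{equation}
Since $\cV\alpha$ is symmetric and $\la\cV\alpha,(1-2\gamma)\cV\alpha\ra$ is real, equation \eqref{eq:alpha} gives
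\[
\frac d{dt}\la\alpha,\cV\alpha\ra=\la\alpha,\dot\cV\alpha\ra+2\Re\la\cV\alpha,\cD\alpha\ra=\la\alpha,\dot\cV\alpha\ra+\tfrac4\hbar\Im\la\cV\alpha,\hat\xi\alpha\ra .
\]
We add \eqref{eq:test} with $b=\xi$. The singular terms cancel, and
\[
\frac d{dt}\cF=\tau(\Op(\dot\xi)\gamma)+\la\alpha,\dot\cV\alpha\ra+\int_{x,p}(\dot Eg^2+2Eg\dot g).
\]
Now $\dot\xi=\dot E(1-2g)-2E\dot g$. Apply Lemma \ref{lem:square} with $e=\dot E$, and set $\dot LB=\Op(\dot E)B+\dot\cV B$. This yields
\begin{equation}\label{eq:dF}
\frac d{dt}\cF=\la q,\Op(\dot E)q\ra+\tau(\Op(\dot E)R)+\la\alpha,\dot L\alpha\ra-2\la\Op(E\dot g),q\ra+O(\hbar^2).
\end{equation}
The first two terms are $O(\delta^2)$ by \eqref{eq:Garding} and \eqref{eq:coercive}.

For the third term, apply $\cD$ to \eqref{eq:La} and use \eqref{eq:Dsymbol}:
\[
\dot L\hat a+L\Op(\dot a)=\hbar\Op(\dot c_1)+O_\sS(\hbar^2).
\]
By \eqref{eq:La} and parity, both $\la\Op(\dot a),L\hat a\ra$ and $\la\hat a,\dot L\hat a\ra$ are $O(\hbar^2)$. Like $L$, the map $\dot L$ is symmetric and commutes with multiplication on the right by $\omega$. Therefore
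\begin{align*}
\la\alpha,\dot L\alpha\ra&=\la\hat a,\dot L\hat a\ra+2\Re\la(\dot L\hat a)\omega,\eta\ra+\la\eta,\dot L\eta\ra\\
&=-2\Re\la\Op(\dot a)\omega,L\eta\ra+O(\delta^2)\\
&=-2\Re\la\Op(\dot a)\omega,L\alpha\ra+O(\delta^2).
\end{align*}
Inserting this in \eqref{eq:dF} proves the lemma.
\end{proof}

\subsection{The Lagrange multiplier}

The term $\cS$ is only $O(\delta)$. The next lemma identifies it with the stiff term $N$ of \eqref{eq:alpha}, tested against the connection.

\begin{lemma}\label{lem:multiplier}
If $Y=Y^T$ and $\|\Lambda(Y-\hat\chi\omega)\|_2\leq C\delta$, then $\Re\la Y,N\ra=\cS+O(\delta^2)$.
\end{lemma}

\begin{proof}
By symmetry, $\la Y,N\ra=2\la Y,N_1\ra$. Inserting $\gamma=\hat g+q$, we write
\[
N_1=(1-2\hat g)L\alpha+Z\alpha-2q\,\cV\alpha,\qquad Z:=\hat\xi-(1-2\hat g)\hat E .
\]

\underline{The first term.} By \eqref{eq:chi} and \eqref{eq:Moyal}, $\|\Lambda((1-2\hat g)Y-\Op(\dot a)\omega)\|_2\leq C\delta$. With \eqref{eq:Lalpha}, this gives
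\[
\la Y,(1-2\hat g)L\alpha\ra=\la\Op(\dot a)\omega,L\alpha\ra+O(\delta^2).
\]

\underline{The second term.} By \eqref{eq:alg} and \eqref{eq:Moyal}, $Z=\frac\hbar i\Op(\{g,E\})+O_\sS(\hbar^2)$. Hence, by parity,
\[
\la Y,Z\alpha\ra=\la\hat\chi,Z\hat a\ra+O(\hbar\delta)=O(\delta^2).
\]

\underline{The third term.} We have $\|\cV\alpha\|\leq C$ and $\cV\alpha=-\Op(Ea)\omega+O(\delta)$, by \eqref{eq:Vbounds} and \eqref{eq:alg}. Therefore
\[
Y(\cV\alpha)^*=\hat\chi\omega(\cV\alpha)^*+O(\delta)=-\hat\chi\Op(Ea)+O(\delta)=-\tfrac12\Op(E\dot g)+O(\delta),
\]
where the last step uses \eqref{eq:chi}. It follows that
\[
-2\la Y,q\,\cV\alpha\ra=-2\la Y(\cV\alpha)^*,q\ra=\la\Op(E\dot g),q\ra+O(\delta^2).
\]
Summing the three terms proves the lemma.
\end{proof}

\subsection{The corrector}\label{sec:corrector}

For a real even symbol $b\in\sS$, define the moment
\[
m_b[B](X)=\int_{\R^d}b^\vee(X,r)B^\sharp(X,r)\,dr,\qquad\text{so that}\qquad\int_{\T^d}\bar f\,m_b[B]\,dX=\la\Op(bf),B\ra .
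\]
With $b_0=a/\int_pa^2$, we set
\begin{equation}\label{eq:K}
\psi=m_{b_0}[\alpha],\qquad\zeta=m_\chi[\alpha],\qquad K=\Im\int_{\T^d}\bar\psi\,\zeta\,dX .
\end{equation}

\begin{lemma}\label{lem:corrector}
We have $|K|\leq C\delta$ and $\hbar\frac d{dt}K=-\cS+O(\delta^2)$.
\end{lemma}

\begin{proof}
\underline{Bounds on the moments.} Since $\|\alpha\|_2\leq C$, both $\psi$ and $\zeta$ are bounded in $L^2$. By \eqref{eq:alphasharp}, we have $m_b[\alpha]=\omega\int_pba+O(\delta)$ and $\hbar\nabla m_b[\alpha]=O(\delta)$. In view of \eqref{eq:orth},
\begin{equation}\label{eq:moments}
\|\psi-\omega\|_{L^2}+\|\zeta\|_{L^2}+\|\hbar\nabla\psi\|_{L^2}+\|\hbar\nabla\zeta\|_{L^2}\leq C\delta .
\end{equation}
In particular, $|K|\leq C\delta$.

\underline{Evolution of the moments.} Use \eqref{eq:alpha} and \eqref{eq:Dkernel}, and integrate by parts in $r$. This gives
\[
(\partial_t+v\cdot\nabla)m_b[\alpha]=-\tfrac i\hbar m_b[N]+\int k_b\,\alpha^\sharp\,dr+\int b^\vee\,(v(X)-v^+)\cdot\nabla_X\alpha^\sharp\,dr,
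\]
where
\[
k_b=(\partial_t+v(X)\cdot\nabla_X)b^\vee+\dv_r(v^-b^\vee)-(\dv v)^+b^\vee .
\]
The function $k_b$ is real and decreases rapidly in $r$, uniformly in $\hbar$. Also $|v(X)-v^+|\leq C\hbar^2|r|^2$. By \eqref{eq:alphasharp}, we conclude that
\[
(\partial_t+v\cdot\nabla)m_b[\alpha]=-\tfrac i\hbar m_b[N]+\sigma_b\,\omega+O(\delta),
\]
where $\sigma_b=\int k_ba^\vee dr$ is real and bounded. Consequently,
\begin{align*}
\frac{dK}{dt}&=\frac1\hbar\Re\int\big(\bar\zeta\,m_{b_0}[N]-\bar\psi\,m_\chi[N]\big)dX\\
&\quad+\Im\int\big(\dv v\,\bar\psi\zeta+\sigma_{b_0}\bar\omega\zeta+\sigma_\chi\bar\psi\omega\big)dX+O(\delta).
\end{align*}
The second line is $O(\delta)$ by \eqref{eq:moments}, because $\sigma_\chi|\omega|^2$ is real. Thus
\begin{equation}\label{eq:dK}
\hbar\frac{dK}{dt}=-\Re\la Y,N\ra+O(\hbar\delta),\qquad Y:=\Op(\chi\psi-b_0\zeta).
\end{equation}

\underline{The test operator.} The symbol of $Y$ is even in $p$, so $Y=Y^T$. Moreover,
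\[
(Y-\hat\chi\omega)^\sharp=\chi^\vee(X,r)\big(\psi(X)-\omega(y)\big)-b_0^\vee(X,r)\,\zeta(X),\qquad y=X-\tfrac{\hbar r}2 .
\]
Multiplication on the left by $\hat p$ acts as $-i(\nabla_r+\frac\hbar2\nabla_X)$, which does not differentiate $\omega(y)$. Hence \eqref{eq:translate} and \eqref{eq:moments} give $\|\Lambda(Y-\hat\chi\omega)\|_2\leq C\delta$. The claim now follows from \eqref{eq:dK} and Lemma \ref{lem:multiplier}.
\end{proof}

\subsection{Gronwall estimate}

\begin{proof}[Proof of part 1 of Theorem \ref{thm:main}]
\underline{Regular solutions.} Lemmas \ref{lem:stress} and \ref{lem:corrector} give
\[
\Big|\frac d{dt}(\cF-\hbar K)\Big|\leq C\delta^2 .
\]
We have $\hbar|K|\leq C\hbar\delta\leq\frac12\delta^2+C\hbar^2$ and $\hbar\leq\delta(0)$. Integration in time therefore yields
\[
\delta(t)^2\leq C\delta(0)^2+C\int_0^t\delta(s)^2ds .
\]
By Gronwall's lemma,
\begin{equation}\label{eq:Gronwall}
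\delta(t)^2\leq C\delta(0)^2,\qquad t\in[0,T].
\end{equation}

\underline{Finite-energy solutions.} Let $J_k=1_{|\hat p|\leq k}$. The pair $(J_k\gamma(0)J_k,J_k\alpha(0)J_k)$ defines a regular state with trace at most $M$, and its modulated energy tends to $\cF(0)$. By Proposition \ref{prop:WP}, the corresponding solutions satisfy $(\gamma_k,\alpha_k)(t)\to(\gamma,\alpha)(t)$ in $\|\cdot\|_2$, and $\tau(\gamma_k(t))\to\tau(\gamma(t))$.

Choose a constant $C$ with $H:=\hat\xi+C\geq1$. Then $\tau(H\gamma)=\sup_s\la H1_{H\leq s},\gamma\ra$ is lower semicontinuous in $\|\cdot\|_2$. So $\cF(t)$ is at most the lower limit of the modulated energies of the approximations, and \eqref{eq:Gronwall} persists.

\underline{Conclusion.} We now have $\delta(t)\leq C\kappa\leq C$. This proves the bound on $\cF$, and \eqref{eq:coercive} gives \eqref{eq:main2}. Since $\hat g=\hat g^2+\hat a^2+O_\sS(\hbar^2)$, identity \eqref{eq:R} gives
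\[
q=q\hat g+\hat gq+q^2+\eta(\hat a\omega)^*+\hat a\omega\eta^*+\eta\eta^*+R+O_\sS(\hbar^2).
\]
By H\"older's inequality and \eqref{eq:coercive}, $\|\Lambda q\Lambda\|_1\leq C(\delta+\delta^2)$. This implies \eqref{eq:main1}, because $\|\Lambda e^{i\theta/\hbar}\Lambda^{-1}\|\leq C$.

In the moving frame, $j=\Re\rho[(\hat p+v)\gamma]$. Also $\rho[\hat g]=n(\mu)$, and $\Re\rho[\hat p\hat g]=0$ by parity. So \eqref{eq:main3} follows from $\|\rho[B]\|_{L^1}\leq\|B\|_1$.
\end{proof}

\subsection{Sharpness of the rate}

\begin{proof}[Proof of part 3 of Theorem \ref{thm:main}]
By uniqueness, $g_\mu$ is radial. Hence $\dot g$ is the sum of a radial function of $p$ and
\[
-|p|^{-1}\partial_{|p|}g\sum_{k,l}p_kp_l\,\partial_kv_l .
\]
By hypothesis, this is not radial for some $(t,x)$, so $\dot g\not\equiv0$. Choose $\phi\in C_c^\infty(0,T)$ such that $b=\phi(t)\dot g$ satisfies $c_0:=\int_0^T\int_{x,p}b\dot g\,dt>0$.

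We integrate \eqref{eq:test} over $[0,T]$. Since $b\in\sS$, this identity also holds for finite-energy solutions. The left side integrates to zero. By \eqref{eq:Dsymbol}, \eqref{eq:Moyal} and parity, the first two terms on the right side add up to $\int_{x,p}\dot bg+O(\|q\|_2+\hbar)$. Moreover, $\int_0^T\int_{x,p}\dot bg\,dt=-c_0$.

For every $\omega$ of modulus one,
\[
\la\cV\alpha,\hat b\alpha\ra=\la\cV\hat a,\hat b\hat a\ra+O(\|\alpha-\hat a\omega\|_2).
\]
The first term on the right is real, because all its kernels are real. Since $\|q\|_2\leq C\kappa$, we obtain
\[
c_0\leq C\kappa+\frac C\hbar\sup_t\inf_\omega\|\alpha-\hat a\omega\|_2 .
\]
We have $\cF(0)\geq-C_0\hbar^2$. So $C\kappa\leq c_0/2$ when $\hbar$ and $\max(\cF(0),0)$ are small, and the claim follows.
\end{proof}

\section{Wellposedness of the BdG equation}\label{sec:WP}

We prove Proposition \ref{prop:WP} in the original frame, with constants that may depend on $\hbar$. See \cite{BSS} for the nonperiodic problem with singular interactions. Let $u(t,s)$ be the unitary propagator of $h(t)$. The coefficients are smooth and bounded with all derivatives, so $u$ is strongly continuous on every Sobolev space $H^k(\R^d)$.

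\underline{Existence and uniqueness.} Let $B(t)=B(t)^T$ be continuous in $\|\cdot\|_2$, with $\|B(t)\|\leq2\|w\|_{L^1}$. Replace $2\cV\alpha$ by $B$ in the Hamiltonian of \eqref{eq:BdG}. The Dyson series gives a unitary propagator, and conjugating $\Gamma(0)$ with it gives states $\Gamma_B(t)$.

For $B=0$ the state $\operatorname{diag}(0,1)$ is stationary. Duhamel's formula therefore shows that $\Gamma_B-\operatorname{diag}(0,1)$ is continuous in $\|\cdot\|_2$. Since $\|\Gamma_B\|\leq1$, it also gives
\[
\|\Gamma_B(t)-\Gamma_{B'}(t)\|_2\leq\|\Gamma_B(0)-\Gamma_{B'}(0)\|_2+C\int_0^t\|B(s)-B'(s)\|_2\,ds .
\]
By \eqref{eq:Vbounds}, the map $B\mapsto2\cV\alpha_B$ preserves our class. It is a contraction for the norm $\sup_te^{-\lambda t}\|\cdot\|_2$ when $\lambda$ is large. This proves existence and uniqueness, and the same inequality gives continuous dependence.

\underline{Regularity.} The solution satisfies, in mild form,
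\begin{align*}
i\hbar\partial_t\gamma&=[h,\gamma]+2(\cV\alpha)\alpha^*-2\alpha(\cV\alpha)^*,\\
i\hbar\partial_t\alpha&=h\alpha+\alpha\bar h+2(\cV\alpha)(1-\bar\gamma)-2\gamma\,\cV\alpha .
\end{align*}
In each of the four nonlinear products, regard the right factor as a given bounded operator. By \eqref{eq:Vbounds}, the resulting linear system is wellposed in the norm $\|\Lambda^k\gamma\|_2+\|\Lambda^k\alpha\|_2$, for every $k\geq0$.

If $\|\Lambda^k\gamma(0)\Lambda^k\|_1$ is finite, then this norm is initially finite by \eqref{eq:R}. By uniqueness for $k=0$, the solution is then continuous in this norm. Next,
\[
\|\Lambda^k(\cV\alpha)\alpha^*\Lambda^k\|_1\leq C\|\Lambda^k\alpha\|_2^2,
\]
so the first equation shows that $\Lambda^k\gamma\Lambda^k$ is continuous in $\|\cdot\|_1$. Its nonlinear term has zero trace, because $\la\alpha,\cV\alpha\ra$ is real. Hence $\tau(\gamma)$ is conserved.

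Finally, the symmetry of $\alpha$ and the Cauchy--Schwarz inequality give $\|\Lambda^k\alpha\Lambda^k\|_2\leq\|\Lambda^{2k}\alpha\|_2$, and likewise for $\gamma$. For regular data, the equations therefore imply the stated differentiability. \qed

\appendix

\section{The gap equation}\label{sec:gap}

We prove Proposition \ref{prop:gap}. In momentum space, $V$ acts as $-w*$. Put
\[
\Phi_\mu(\Delta)=w*\frac{\Delta}{\sqrt{\xi_\mu^2+\Delta^2}} .
\]
On nonnegative functions, $\Phi_\mu$ is monotone and bounded by $\|w\|_{L^1}$. Fix $k_0>0$ such that $w(k)\geq w(0)/2$ for $|k|\leq2k_0$.

\underline{Existence.} By monotone iteration, it suffices to find a nonzero bounded $\Delta\geq0$ with $\Phi_\mu(\Delta)\geq\Delta$.

If $\mu>0$, take $\Delta=s1_S$, where $S$ is the $k_0$-neighbourhood of the sphere $\{\xi_\mu=0\}$. Every $p\in S$ lies within distance $k_0$ of a point $p_0$ of this sphere, so
\[
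\Phi_\mu(\Delta)(p)\geq\frac{s\,w(0)}2\int_{|k-p_0|\leq k_0}\frac{dk}{\sqrt{\xi_\mu(k)^2+s^2}} .
\]
The integral does not depend on $p_0$ and diverges as $s\to0$. Hence small $s$ will do.

If $\mu_*<\mu\leq0$, then $\frac12|p|^2-w*$ has a ground state $\phi\geq0$ with eigenvalue $\mu_*$. Take $\Delta=s\,w*\phi=s(\frac12|p|^2-\mu_*)\phi$, with $s$ so small that $\Delta\leq\mu-\mu_*$. Then $\sqrt{\xi_\mu^2+\Delta^2}\leq\frac12|p|^2-\mu_*$, so $\Phi_\mu(\Delta)\geq s\,w*\phi=\Delta$.

\underline{Positivity and decay.} A nonzero bounded solution $\Delta\geq0$ is smooth. If it is positive at a point, then it is positive on the ball of radius $k_0$ about that point. So it is positive everywhere, and $E\geq c\la p\ra^2$. Each substitution in $\Delta=w*(\Delta/E)$ gains two powers of decay, and derivatives can be put on $w$. Thus $\Delta$ is a Schwartz function.

\underline{Part 2.} Since $w*a=Ea$ and $a>0$,
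\begin{equation}\label{eq:gsr}
\int E|f|^2-\int\bar f\,w*f=\frac12\iint w(p-k)\,a(p)a(k)\Big|\frac{f(p)}{a(p)}-\frac{f(k)}{a(k)}\Big|^2dp\,dk .
\end{equation}
This is nonnegative, and it vanishes only if $f/a$ is constant.

\underline{Uniqueness.} Given two positive solutions, apply \eqref{eq:gsr} for each of them to the pair function of the other, and add. This gives $\int(E_2-E_1)(a_1^2-a_2^2)\geq0$. Since $4a_i^2=1-\xi^2/E_i^2$, the integrand is negative wherever $E_1\neq E_2$ and $\xi\neq0$. So the two solutions agree. Evenness follows from uniqueness.

\underline{Dependence on $\mu$.} The map $(\mu,\Delta)\mapsto\Phi_\mu(\Delta)$ is smooth near $(\mu,\Delta_\mu)$ in $\R\times C_b(\R^d;\R)$. Its derivative in $\Delta$ is the compact operator $f\mapsto w*(\xi^2E^{-3}f)$. A fixed point $f$ of this operator decreases rapidly. By \eqref{eq:gsr}, the function $f_1=\xi^2E^{-3}f$ satisfies
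\[
\int E^3\xi^{-2}f_1^2=\int f_1\,w*f_1\leq\int Ef_1^2 .
\]
Since $E^2>\xi^2$, this forces $f=0$. The implicit function theorem gives a smooth branch of real solutions $\Delta'$ for $\mu'$ near $\mu$. By the bootstrap above, the branch is smooth in the Schwartz space.

It remains to see that $\Delta'\geq0$. The operator $w*$ is relatively compact with respect to $E$, and $\inf E>0$. So zero is a simple isolated eigenvalue at the bottom of the spectrum of $E-w*$. Since $\|E'-E\|_\infty$ is small, the zero mode $a'=\Delta'/(2E')$ of $E'-w*$ is its unique ground state up to a factor. As $w\geq0$, the function $|a'|$ is a ground state too. Hence $a'$ has one sign, which is positive by continuity. Thus $\Delta'=\Delta_{\mu'}$.

\underline{Part 3.} Use $\xi_\mu=E_\mu(1-2g_\mu)$ and $g_\nu=g_\nu^2+a_\nu^2$ to obtain, for $\mu,\nu>\mu_*$,
\[
\int_p\big(\xi_\mu g_\nu-a_\nu\,w*a_\nu\big)+P(\mu)=\int_pE_\mu(g_\nu-g_\mu)^2+\int_pa_\nu(E_\mu-w*)a_\nu .
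\]
Subtract the same identity with $\mu=\nu$, whose right side is zero. By \eqref{eq:gsr},
\[
P(\mu)-P(\nu)-(\mu-\nu)\,n(\nu)\geq\int_pE_\mu(g_\nu-g_\mu)^2 .
\]
Hence $P'=n$ and $n'\geq2\int_pE(\partial_\mu g)^2$.

Suppose that $\partial_\mu g\equiv0$ at some $\mu$. Since $a^2=g-g^2$ and $a>0$, we get $\partial_\mu a\equiv0$, and so $\partial_\mu\Delta=2w*\partial_\mu a=0$. But then \eqref{eq:eos} gives $\partial_\mu g=\Delta^2/(2E^3)>0$, a contradiction. Therefore $n'>0$. \qed

\end{document}
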